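\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{probs}[thm]{Problems}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vp}{\varepsilon}
\def\Span{\operatorname{span}}
\def\supp{\operatorname{supp}}
\def\dist{\operatorname{dist}}
\allowdisplaybreaks

\begin{document}

\title[Schauder bases of translates]{Schauder bases and unconditional FDDs of translates for $L_p(\R^d)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46B15, 46E30, 42C15}

\begin{abstract}
We prove that for every $1<p<\infty$ and $d\in\N$ the space $L_p(\R^d)$ has a Schauder basis consisting of translates of one function. Moreover, this basis can be blocked into an unconditional finite dimensional decomposition. Bases of translates were previously known only for $d=1$ and $p\ge2$. The translation parameters can be taken from any given unbounded set if $p>2$, and asymptotically close to $\Z^d$ if $p\le 2$. This answers three problems of Freeman, Odell, Schlumprecht and Zs\'ak.
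\end{abstract}

\maketitle

\section{Introduction}

For $\lambda\in\R^d$ and a function $f$ on $\R^d$ we write $T_\lambda f=f(\cdot-\lambda)$. We are interested in the coordinate systems for $L_p(\R^d)$ that can be formed from the translates of a single $f$. The question whether $L_2(\R)$ has a Schauder basis of the form $(T_{\lambda_i}f)$ goes back to Olson and Zalik \cite{OZ}, and it was asked for $L_p(\R)$ in \cite{OSSZ}. There is no such basis for $p=1$ \cite{OSSZ}. There is no unconditional one for any $p$, as was shown in \cite{OZ} for $p=2$, in \cite{OSSZ} for $p\le4$, and in \cite{FOSZ} in general.

Freeman, Odell, Schlumprecht and Zs\'ak \cite{FOSZ} also obtained two positive results for $p>2$. Every unbounded sequence in $\R^d$ supports an unconditional Schauder frame of translates for $L_p(\R^d)$. Also, some sequence of translates can be blocked into an unconditional finite dimensional decomposition (FDD) of a complemented copy of $L_p$ inside $L_p(\R)$. They ended with three problems. The first asks for a basis of translates for $L_p(\R)$, $1<p<\infty$. The second asks, for $1<p<2$, for a basic sequence of translates whose closed span contains $L_p$. The third asks for translates which can be blocked into an FDD, if possible unconditional, of all of $L_p(\R)$.

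Lev and Tselishchev proved that $L_p(\R)$ has no unconditional Schauder frame of translates if $p\le2$ \cite{LT1}. They constructed conditional frames with uniformly separated parameters, first for $p=2$ \cite{LT2} and then for $p>(1+\sqrt5)/2$ \cite{LT3}. Below this exponent their main lemma fails (see the remarks in \cite[Section 3]{LT3}), and no such frames were known. Recently Freeman, Liehr and Taylor \cite{FLT} constructed Schauder bases of translates for $L_p(\R)$ when $2\le p<\infty$, with parameters from any given unbounded set when $p>2$. Their proof for $p=2$ goes through Plancherel's theorem, and the range $1<p<2$ remained open.

We settle the whole range. In Section~\ref{S2} we show that for all $1<p<\infty$ and $d\in\N$ there is a Schauder basis of translates for $L_p(\R^d)$ which can be blocked into an unconditional FDD. So all three problems of \cite{FOSZ} have a positive answer. As far as we know, the statement about FDDs is new for every $p$. The result cannot be extended to $p=1$, and the blocks cannot all be one dimensional, at least for $d=1$. For $p\le 2$ our parameters approach $\Z^d$, whereas integer translates are never complete in $L_p(\R)$ in that range \cite{AO}. We do not recover the additional properties obtained in \cite{FLT}, namely an entire generator, a nonnegative one for $p>2$, and a basis constant close to $1$ for $p=2$.

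The theorem is reduced in Section~\ref{S2} to a finite dimensional statement. This is easy for $p>2$, and for $p\le2$ it rests on two ideas. In Section~\ref{S3} we move the parameters slightly to make them rationally independent. We can then add to $f$ a small function on which the translations act like any prescribed commuting isometries. In Section~\ref{S4} we convolve $f$ with $kn$ sequences close to $\delta_0$ and obtain of the order of $n^k$ approximations of a given function by disjoint sets of translates. Taking $k$ large removes the restriction on $p$. In Section~\ref{S5} we use the first idea to turn these approximations into a basic sequence with complemented span. Section~\ref{S6} lists some problems.

We work over the reals, and the complex case follows by complexification. We write $L_p=L_p(\R^d)$ and $\frac1p+\frac1q=1$. All sets are measurable, and $L_p(K)$ is the space of functions in $L_p$ that vanish off $K$. The letter $C$ denotes constants which depend only on $p$ and may change from line to line.

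\section{Bases of translates}\label{S2}

\begin{thm}\label{T:main}
Let $1<p<\infty$ and $d\in\N$. There exist $f\in L_p(\R^d)$ and a sequence $(\lambda_i)_{i=1}^\infty$ in $\R^d$ such that
\begin{itemize}
\item[i)] $(T_{\lambda_i}f)_{i=1}^\infty$ is a Schauder basis of $L_p(\R^d)$;
\item[ii)] for some partition of $\N$ into successive finite intervals $(J_m)$, the spaces $\Span\{T_{\lambda_i}f:i\in J_m\}$ form an unconditional FDD of $L_p(\R^d)$.
\end{itemize}
If $p>2$, the $\lambda_i$ can be chosen in any given unbounded set $\Lambda_0\subset\R^d$. If $p\le2$, they can be chosen so that $\dist(\lambda_i,\Z^d)\to0$.
\end{thm}

Call $\lambda$ \emph{$\vp$-admissible} if either $p>2$ and $\lambda\in\Lambda_0$, or $p\le2$ and $\dist(\lambda,\Z^d)<\vp$. Let $\mathcal O=\{f\in L_p:\frac12<\|f\|<2\}$. The theorem will be deduced from the following statement, in which it is essential that $C_0$ does not depend on $\phi$.

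\begin{prop}\label{P:block}
There is $C_0\ge1$, depending only on $p$, with the following property. Let $\U\subset\mathcal O$ be nonempty and open, let $\phi\in L_p$, let $K\subset\R^d$ be bounded, and let $\vp>0$. Then there exist $f\in\U$, $\vp$-admissible points $\lambda_1,\dots,\lambda_N$ and a normed space $M=(\R^N,\|\cdot\|_M)$ such that
\begin{itemize}
\item[i)] the unit vector basis of $M$ has basis constant at most $C_0$;
\item[ii)] there are a bounded set $K'$ disjoint from $K$, and operators $A:M\to L_p(K')$ and $B:L_p(K')\to M$ of norm at most $C_0$, with $BA=Id_M$;
\item[iii)] for some $z^*\in M^*$ of norm one and all $c\ne0$ in $M$,
\[
\Big\|\sum_{i=1}^Nc_iT_{\lambda_i}f-Ac-z^*(c)\phi\Big\|<\vp\|c\|_M .
\]
\end{itemize}
\end{prop}

The case $p\le2$ is proved in Section~\ref{S5}. For $p>2$ we use the perturbation from \cite[Theorem 3.2]{FOSZ} with a different normalization.

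\begin{proof}[Proof of Proposition \ref{P:block} for $p>2$]
As $z^*$ is to have norm one, we may assume that $\phi$ has bounded support. Take $f_0\in\U$ with bounded support. Given $N$, choose $\lambda_1,\dots,\lambda_N\in\Lambda_0$ with $|\lambda_{i+1}|\ge10|\lambda_i|$. If $|\lambda_1|$ is large enough, then the $T_{\lambda_i}f_0$ are disjointly supported off $K$, the $T_{-\lambda_j}\phi$ are disjointly supported, and so are the $T_{\lambda_i-\lambda_j}\phi$ with $i\ne j$. Put $M=\ell_p^N$ and
\[
Ac=\sum_ic_iT_{\lambda_i}f_0,\quad z^*(c)=N^{-1/q}\sum_ic_i,\quad f=f_0+N^{-1/q}\sum_jT_{-\lambda_j}\phi .
\]
Then i) and ii) hold with $C_0=2$, where $B$ is given by norming functionals of the $T_{\lambda_i}f_0$. We have $\|f-f_0\|=N^{1/p-1/q}\|\phi\|$, and the left side of iii) equals
\[
N^{-1/q}\Big\|\sum_{i\ne j}c_iT_{\lambda_i-\lambda_j}\phi\Big\|\le N^{1/p-1/q}\|\phi\|\,\|c\|_p .
\]
Since $p>q$, it suffices to take $N$ large.
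\end{proof}

The span in Proposition~\ref{P:block} is only tilted towards $\phi$. By repeating the step we can make it almost contain a given vector.

\begin{lem}\label{L:absorb}
There is $C_1$, depending only on $p$, with the following property. Let $\U$, $K$ and $\vp$ be as above, and let $e\in L_p(K)$ have norm one. Then there exist a nonempty open set $\U'\subset\U$, a bounded set $K'$ disjoint from $K$, a $C_1$-complemented subspace $H$ of $L_p(K')$, a basis $(x_i)_{i=1}^N$ of $\R e\oplus H$ with basis constant at most $C_1$, and $\vp$-admissible points $(\lambda_i)_{i=1}^N$ such that
\[
\Big\|\sum_ic_i(T_{\lambda_i}f-x_i)\Big\|\le\vp\Big\|\sum_ic_ix_i\Big\|\qquad(f\in\U',\ c\in\R^N).
\]
\end{lem}

\begin{proof}
Fix an integer $t\ge4$ and $0<\delta<\vp$. Let $M_0=\R$, $z_0=1$, $z_0^*(a)=a$ and $A_0a=ae$. For $j=1,\dots,t$ apply Proposition~\ref{P:block} with error $\delta/t$, with $\phi=2A_{j-1}z_{j-1}$, and with the set $K\cup K_1\cup\dots\cup K_{j-1}$. We obtain $M_j$, $K_j$, $A_j$, $B_j$ and $z_j^*$, and we choose $z_j\in M_j$ with $\|z_j\|=z_j^*(z_j)=1$. Condition iii) is open in $f$, so after each step we may shrink $\U$ to the set on which it holds. Let $\U'$ be the last of these sets, and let $K'=K_1\cup\dots\cup K_t$.

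Put $M=(\bigoplus_{j=1}^tM_j)_p$ and $E=M_0\oplus_pM$, and regard the $z_j^*$ as functionals on $E$. The unit vectors of $M_1,\dots,M_t$, listed in this order, form a basis $(u_i)_{i=1}^N$ of $M$ with constant at most $C_0$. We list the points $\lambda_i$ in the same order. The operator $A=\bigoplus_{j=0}^t A_j$ satisfies $C_0^{-1}\|y\|\le\|Ay\|\le C_0\|y\|$ on $E$. For $f\in\U'$ and $c\in M$,
\[
\Big\|\sum_ic_iT_{\lambda_i}f-AVc\Big\|\le\delta\|c\|,\quad\text{where}\quad Vc=c+2\sum_{j=1}^tz_j^*(c)z_{j-1}.
\]
Clearly $\|V\|\le3$. Write $a_j=z_j^*(c)$, so that $a_0=0$. Then $z_{j-1}^*(Vc)=2a_j+a_{j-1}$ for $1\le j\le t$, and therefore $\|Vc\|\ge\|a\|_p$. It follows that $\|c\|\le\|Vc\|+2\|a\|_p\le3\|Vc\|$.

Let $\psi=\sum_{j=1}^t(-2)^{j-t}z_j^*$. Then $\|\psi\|\le2$, $\psi(z_0)=0$, $\psi(z_t)=1$ and $\psi(Vc)=(-2)^{1-t}a_1$. Hence $V'c=Vc-\psi(Vc)z_t$ satisfies
\[
\|V-V'\|\le2^{1-t}\quad\text{and}\quad\tfrac16\|c\|\le\|V'c\|\le4\|c\|.
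\]
By counting dimensions, $V'$ maps $M$ onto $\ker\psi=M_0\oplus(M\cap\ker\psi)$. Put $H=A(M\cap\ker\psi)$ and $x_i=AV'u_i$. With $B=\bigoplus_{j=1}^t B_j$, the map $y\mapsto A(By-\psi(By)z_t)$ projects $L_p(K')$ onto $H$ and has norm at most $3C_0^2$. The basis constant of $(x_i)$ is at most $24C_0^3$. The asserted inequality holds with $6C_0(\delta+2^{1-t}C_0)$ in place of $\vp$, so we choose $t$ large and $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Fix a bijection $m\mapsto(i(m),j(m))$ of $\N$ onto $\{0,1,\dots\}\times\N$ with $i(m)<m$, and positive numbers $\vp_m$ whose sum is small in terms of $p$. Let $\U_0=\mathcal O$, let $K_0$ be the unit cube, and let $(w_{0,j})_{j\in\N}$ be a normalized unconditional basis of $L_p(K_0)$ which is isometrically equivalent to the Haar basis.

At step $m\ge1$ apply Lemma~\ref{L:absorb} to $\U_{m-1}$, $K=K_0\cup\dots\cup K_{m-1}$, $\vp_m$ and $e_m=w_{i(m),j(m)}$. We get $\U'$, $K'$, a space $H_m$, a basis $(x_{m,i})_i$ of $E_m=\R e_m\oplus H_m$, and points $(\lambda_{m,i})_i$. Let $\U_m$ be an open ball of radius less than $1/m$ whose closure lies in $\U'$. Enlarge $K'$ to a bounded set $K_m$ disjoint from $K$, so that $K_m\setminus K'$ has positive measure and $K\cup K_m$ contains $[-m,m]^d$.

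Write $L_p(K')=H_m\oplus W$, where $W$ is the kernel of the given projection, and put $W_m=W\oplus L_p(K_m\setminus K')$. Pe{\l}czy\'nski's decomposition method gives
\[
L_p\simeq\ell_p(W)\oplus\ell_p(H_m)\simeq W\oplus\ell_p(W)\oplus\ell_p(H_m)\simeq W\oplus L_p\simeq W_m ,
\]
with constants depending only on $p$. So $W_m$ has a normalized $C$-unconditional basis $(w_{m,j})_{j\in\N}$. This completes step $m$.

Now $L_p$ is the $\ell_p$-sum of the spaces $L_p(K_m)$. Hence all the $H_m$ together with all the lines $\R w_{m,j}$ form a $C$-unconditional FDD of $L_p$. The sequence $(e_m)$ enumerates the $w_{m,j}$, so $(E_m)$ is also a $C$-unconditional FDD. Its coordinate projections $P_m$ have norm at most $C$, and the $x_{m,i}$ in lexicographic order form a Schauder basis of $L_p$.

Let $f$ be the common point of the $\U_m$. Define $R_m:E_m\to L_p$ by $R_mx_{m,i}=T_{\lambda_{m,i}}f-x_{m,i}$. Then $\|\sum_mR_mP_m\|\le C\sum_m\vp_m<1$. Thus $Id+\sum_mR_mP_m$ is an automorphism of $L_p$ which sends $x_{m,i}$ to $T_{\lambda_{m,i}}f$. This proves i) and ii). The assertions about the parameters hold because $\lambda_{m,i}$ is $\vp_m$-admissible.
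\end{proof}

\begin{cor}
Let $1\le p<\infty$ and $d\in\N$. Then $L_p(\R^d)$ has a Schauder basis of translates of one function if and only if $p>1$. In particular, for every $p>1$ it has a Schauder frame of translates with uniformly separated parameters.
\end{cor}

\begin{proof}
The coefficient functionals of a basis $(T_{\lambda_i}f)$ are uniformly bounded. By continuity of translation, the $\lambda_i$ are therefore uniformly separated. For $p=1$ we argue as in \cite{OSSZ}. Separation gives $\sum_i\|(T_{\lambda_i}f)|_I\|_1<\infty$ for a cube $I$. Then restriction to $I$ is a compact operator on $L_1(\R^d)$, which is absurd.
\end{proof}

\section{Orbits of commuting isometries}\label{S3}

Let $\mathcal I$ be a finite set. We call $V:\R^{\mathcal I}\to E$ an \emph{orbit operator} of \emph{size} $\|h\|$ if $E$ is isometric to $L_p[0,1]$ and
\[
Vc=\sum_{i\in\mathcal I}c_iU_ih
\]
for some $h\in E$ and some commuting surjective linear isometries $U_i$ of $E$. If $V_1$ and $V_2$ are orbit operators, then so is $c\mapsto(V_1c,V_2c)\in E_1\oplus_pE_2$, and its size is at most the sum of their sizes.

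Every orbit operator can be imitated by translations. The proof is the averaging argument familiar from transference \cite{CW}.

\begin{lem}\label{L:transfer}
Let $E$, $h$ and $(U_i)$ be as above. Let $(\lambda_i)_{i\in\mathcal I}\subset\R^d$, let $K$ be bounded, and let $\delta>0$. Then there exist points $\lambda_i'$ with $|\lambda_i'-\lambda_i|<\delta$, a bounded set $K'$ disjoint from $K$, and an isometric embedding $J:E\to L_p(K')$ with a left inverse of norm one, such that
\[
\|T_{\lambda_i'}Jh-JU_ih\|<\delta\qquad(i\in\mathcal I).
\]
\end{lem}

\begin{proof}
Choose the $\lambda_i'$ linearly independent over $\mathbb Q$. For $\gamma\in\Z^{\mathcal I}$ put $\pi(\gamma)=\sum_i\gamma_i\lambda_i'$ and $U^\gamma=\prod_iU_i^{\gamma_i}$. Let $F=\{1,\dots,m\}^{\mathcal I}$. Since $\pi$ is injective, there is a small cube $I$ such that the cubes $I+\pi(\gamma)$, $\gamma\in F$, are disjoint from each other and from $K$. Let $K'$ be their union. Identify $E$ isometrically with $L_p(I)$, and set
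\[
Jv=|F|^{-1/p}\sum_{\gamma\in F}T_{\pi(\gamma)}U^{-\gamma}v .
\]
This is an isometry. By H\"older's inequality its left inverse
\[
y\mapsto|F|^{-1/q}\sum_{\gamma\in F}U^\gamma\big((T_{-\pi(\gamma)}y)|_I\big)
\]
has norm one. The function $T_{\lambda_i'}Jh$ is given by the same formula as $JU_ih$, with $F$ shifted by the $i$th unit vector. So their difference consists of two sums, each with $|F|/m$ disjointly supported terms. Its norm is at most $2m^{-1/p}\|h\|$, and we take $m$ large.
\end{proof}

Next we produce orbit operators. Let $S=\{\pm1,\dots,\pm n\}$, and let $\mathcal I$ consist of the pairs $(l,m)$ with $l$ in a finite set and $m\in S$. We write $c\in\R^{\mathcal I}$ as $(c_l)$ with $c_l\in\R^S$, and we define $c^\pm$ by $c_l^\pm(m)=\frac12(c_l(m)\pm c_l(-m))$. For a vector $y\in E$ and a scalar sequence $v$ we write $y\otimes v=(v(j)y)_j\in\ell_p(E)$.

\begin{lem}\label{L:dilate}
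Let $1<p\le2$, let $E\ne\{0\}$ be a separable $L_p$-space, let $h\in E$, and let $(U_l)$ be commuting surjective isometries of $E$. Let $W_l:\R^S\to\R^N$ be matrices whose entries have modulus at most $\kappa>0$. Put
\[
Vc=\sum_lU_lh\otimes W_lc_l\in\ell_p^N(E),\qquad\eta=\kappa N^{1/p}\|h\| .
\]
Then there are an orbit operator $\widetilde V$ of size at most $2\eta$ and an operator $R$ of norm at most $4$ such that $R\widetilde V=V$ and
\[
\|\widetilde Vc\|\le\|Vc^+\|+\|Vc^-\|+4\eta\|c^-\|_p\qquad(c\in\R^{\mathcal I}).
\]
\end{lem}

\begin{proof}
The operator $c\mapsto(Vc^+,Vc^-)\in\ell_p^{2N}(E)$ has the same form as $V$. Its matrices have $2N$ rows, each of which is an even or an odd function of $m$, and their entries are still bounded by $\kappa$. Write the $(j,m)$ entry of the $l$th matrix as $\kappa\cos\theta_{l,m}(j)$ with $0\le\theta_{l,m}(j)\le\pi$. Then $\sin\theta_{l,m}(j)=\sin\theta_{l,-m}(j)$.

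Let $\omega=(\omega_{l,m})_{m>0}$ be independent symmetric random signs, and put $\omega_{l,-m}=-\omega_{l,m}$. Let $u$ be uniformly distributed on $\T=\R/2\pi\Z$ and independent of $\omega$. Let $\widetilde E$ be the $L_p$-space of $E$-valued functions of $(j,\omega,u)$, with counting measure in $j\in\{1,\dots,2N\}$. It is separable and atomless, hence isometric to $L_p[0,1]$. The formula
\[
(\widetilde U_{l,m}y)(j,\omega,u)=U_l\,y\big(j,\omega,u-\omega_{l,m}\theta_{l,m}(j)\big)
\]
defines commuting surjective isometries of $\widetilde E$. The function $\widetilde h=\kappa\cos(u)\,h$ has norm at most $2\eta$. The corresponding orbit operator is
\[
(\widetilde Vc)(j,\omega,u)=\cos u\,(Vc^+,Vc^-)_j+2\kappa\sin u\sum_l\sum_{m>0}\omega_{l,m}\,c_l^-(m)\sin\theta_{l,m}(j)\,U_lh .
\]
Since $p\le2$, we have $\E\|\sum_i\omega_iy_i\|^p\le\sum_i\|y_i\|^p$ for all $y_i\in E$. So the second term has norm at most $2\kappa(2N)^{1/p}\|h\|\,\|c^-\|_p\le4\eta\|c^-\|_p$. Finally, let $R$ multiply by $2\cos u$, average over $(\omega,u)$, and add the coordinates $j$ and $j+N$.
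\end{proof}

\section{Approximation by translates}\label{S4}

In this section and the next, $1<p\le2$. We first arrange that the function to be approximated is a combination of translates of the generator.

\begin{lem}\label{L:dense}
Let $f_0,\phi_0\in L_p$ and $\vp>0$. There exist $f\in L_p$ with bounded support and $\phi\in\Span\{T_\rho f:|\rho|<\vp\}$ such that $\|f-f_0\|<\vp$ and $\|\phi-\phi_0\|<\vp$.
\end{lem}

\begin{proof}
Let $\mathcal S_L\subset L_p$ consist of the real functions whose Fourier transform is a finite linear combination of indicators of the cubes $L^{-1}(\gamma+[-\frac12,\frac12]^d)$, $\gamma\in\Z^d$. We claim that $\dist(f_0,\mathcal S_L)\to0$ as $L\to\infty$. By density of tensor products it suffices to consider $d=1$ and $\widehat f_0\in C_c^\infty$. Let $\widehat g$ equal $\widehat f_0(\gamma/L)$ on the $\gamma$th interval. Then $\widehat g-\widehat f_0$ has $L_1$-norm $O(1/L)$ and total variation $O(1)$. Hence $|g(x)-f_0(x)|=O(\min(1/L,1/|x|))$, and $\|g-f_0\|=O(L^{-1/q})$.

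Fix $L$ and $g\in\mathcal S_L$ with $\|g-f_0\|<\vp$. The real functions $\psi$ for which $\widehat\psi\in C_c^\infty$ is supported away from the boundaries of the cubes are dense in $L_p$. Again it suffices to take $d=1$. If $y\in L_q$ annihilates all such $\psi$, then $\widehat y$ has discrete support. So $y*\chi$ is an exponential polynomial in $L_q$, and thus zero, whenever $\widehat\chi\in C_c^\infty$. This gives $y=0$.

Choose such a $\psi$ with $\|\psi-\phi_0\|<\vp$. After a small change of $g$ within $\mathcal S_L$, we may assume that $\widehat g\ne0$ on every cube that meets $\supp\widehat\psi$. Then $\psi=\chi*g$ for a Schwartz function $\chi$. For $y\in L_q$ the function $\rho\mapsto\langle y,T_\rho g\rangle$ is real analytic, because $\widehat g$ has compact support. If it vanishes for $|\rho|<\vp$, then it vanishes identically, and $\langle y,\psi\rangle=0$. Thus some finite combination of the $T_\rho g$ with $|\rho|<\vp$ is within $\vp$ of $\phi_0$. Now replace $g$ by its restriction $f$ to a large ball.
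\end{proof}

Fix the integers
\[
k_0=\lceil3q\rceil,\qquad k=2k_0+4,\qquad r=\lceil2q(k^2+2)\rceil .
\]
A \emph{dyadic interval} in $\{0,\dots,2^s-1\}$ is a set of the form $\{j2^i,\dots,(j+1)2^i-1\}$. The mean of the coordinates of $x\in\R^{2^s}$ is denoted by $\bar x$. From now on, $O(\cdot)$ and $o(\cdot)$ refer to $n\to\infty$ and may depend on the given functions, whereas $C$ still depends only on $p$.

\begin{prop}\label{P:many}
Let $f\in\mathcal O$ have bounded support, and let $\phi\in\Span\{T_\rho f:|\rho|<\vp\}$. For every sufficiently large power $n$ of $2$ there exist $s\in\N$ with $2^s\le n^{k^2}$, a function $g\in L_p$ with bounded support, and $\vp$-admissible points $\sigma_l$ and scalars $t_l=O(1)$, $0\le l<2^s$, such that
\begin{itemize}
\item[i)] $\|g-f\|\le Cn^{-2}$;
\item[ii)] the $T_{\sigma_l}f$ are disjointly supported, and $\|\sum_lx_lT_{\sigma_l}g\|\le C\|x\|_p$ for all $x\in\R^{2^s}$;
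\item[iii)] if $0\le i\le s$ and $x$ is constant on each dyadic interval of length $2^i$, then
\[
\Big\|\sum_lx_lt_lT_{\sigma_l}g-n^k\bar x\,\phi\Big\|\le O(n^{k-2})\,2^{-i/p}\|x\|_p .
\]
\end{itemize}
\end{prop}

We will use products of one-variable factors with separated spectra, as in \cite{KO} and \cite[Section 3]{LT3}. In the localization lemma of \cite{LT3} each approximation uses one factor of the product. Here each one uses $k$ factors, and the translates are not ordered by size.

We need some sequences on $\Z$. Fix even $C^\infty$ functions $\beta_0,\beta_1:\R\to[0,1]$ with disjoint supports in $(-1,1)$, such that $\beta_0\ne0$ and $\beta_1(0)=1$. Put $\beta_{j,N}(m)=\beta_j(m/N)$. For $a\in\N$ let $u_a$ be the uniform probability on $\{1,\dots,a\}$, and put
\[
\mu_a=(\delta_0-u_a)^{*r},\qquad\nu_a=\delta_0-\mu_a .
\]
The binomial formula shows that $\nu_a$ is supported in $[1,ra]$ and that
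\begin{equation}\label{E:nu}
\|\nu_a\|_1\le C,\qquad\|\nu_a\|_\infty\le C/a,\qquad\|\nu_a\|_q\le\|\nu_a\|_p\le Ca^{-1/q}.
\end{equation}
Convolution with $\mu_a$ is an average of products of $r$ difference operators with steps at most $a$. Hence $|\beta_{j,N}*\mu_a|\le C(a/N)^r$. For $a\le N$ this sequence has at most $CN$ nonzero terms, so
\begin{equation}\label{E:kill}
\|\beta_{j,N}*\mu_a\|_p\le CN(a/N)^r\qquad(j=0,1).
\end{equation}

\begin{proof}[Proof of Proposition \ref{P:many}]
Write $\phi=\frac1P\sum_{j=1}^P\xi_jT_{\rho_j}f$, where $P$ is a power of $2$ and $|\rho_j|<\vp$. Extend $\xi_j$ and $\rho_j$ periodically in $j$, and let $n\ge\max(P,2)$. Put $a=n^{k_0}$, $N=a^2$, $\mu=\mu_a$ and $b=\delta_0-\beta_{1,N}$. Then $|b|\le1$, and $b$ is supported in $\{\pm1,\dots,\pm N\}$. By \eqref{E:nu} and \eqref{E:kill}, each of $\mu$, $|\mu|$ and $b*\mu$ is within $Cn^{-3}$ of $\delta_0$ in $\ell_p(\Z)$. The $\ell_p$-norm is multiplicative on tensor products. Therefore every tensor product $y$ of at most $kn$ of these sequences satisfies
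\begin{equation}\label{E:tensor}
\|y-\delta_0\|_p\le(1+Cn^{-3})^{kn}-1\le Cn^{-2}.
\end{equation}

Let $e_1,\dots,e_n$ be the unit vectors of $\Z^n$, and let
\[
\Sigma=\{me_j:1\le j\le n,\ 1\le|m|\le N\},\qquad\Gamma=(\Z^n)^k,\qquad\Theta=\mu^{\otimes kn}\in\ell_p(\Gamma).
\]
The set $\Sigma^k\subset\Gamma$ has $2^s=(2nN)^k\le n^{k^2}$ elements. We list them as
\[
\gamma_l=(m_1e_{j_1},\dots,m_ke_{j_k}),\qquad0\le l<2^s,
\]
in the lexicographic order of $(j_1,\dots,j_k,m_1,\dots,m_k)$. A \emph{face} is a set of indices on which $(j_1,\dots,j_k)$ is fixed. There are $n^k$ faces, and they are the dyadic intervals of length $(2N)^k$.

Let $K_0$ be a bounded set containing the supports of $f$ and of the $T_{\rho_j}f$. Let $\Gamma_0\subset\Gamma$ be a finite set containing $\supp\Theta+(\Sigma^k\cup\{0\})$. Choose a homomorphism $\pi:\Gamma\to\Z^d$ such that the sets $K_0+\pi(\gamma)$, $\gamma\in\Gamma_0$, are disjoint. For instance, send the generators of $\Gamma$ to rapidly growing multiples of one vector. Define
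\[
g=\sum_\gamma\Theta(\gamma)T_{\pi(\gamma)}f,\qquad\sigma_l=\pi(\gamma_l)+\rho_{j_k},\qquad t_l=\xi_{j_k}b(m_1)\cdots b(m_k).
\]
Then i) follows from \eqref{E:tensor}, and the $T_{\sigma_l}f$ are disjointly supported.

To finish ii), let $x=\sum_{j=1}^nx^j$ be supported in $\Sigma$, with $x^j$ on the $j$th axis. Let $y^j$ be the convolution of $x^j$ with $|\mu|$ along that axis. Since $x^j(0)=0$, \eqref{E:nu} and \eqref{E:tensor} give
\[
\|y^j\|_p\le C\|x^j\|_p,\quad|y^j(0)|\le Cn^{-3}\|x\|_p,\quad\big\|x^j*|\mu|^{\otimes n}-y^j\big\|_p\le Cn^{-2}\|x\|_p .
\]
The axes meet only at the origin, so $\|x*|\mu|^{\otimes n}\|_p\le C\|x\|_p$. Applying this in each of the $k$ factors of $\Gamma$, we see that convolution with $|\Theta|$ has norm at most $C$ from $\ell_p(\Sigma^k)$ to $\ell_p(\Gamma)$. Now ii) follows from
\[
\Big\|\sum_lx_lT_{\sigma_l}g\Big\|^p\le\|f\|^p\sum_\gamma\Big(\sum_l|x_l|\,|\Theta(\gamma-\gamma_l)|\Big)^p .
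\]

We turn to iii). Put $Yx=\sum_lx_lt_lT_{\sigma_l}g$. For a face $F$ we have
\begin{equation}\label{E:face}
Y(x\one_F)=\xi_{j_k}\sum_\gamma y_F(\gamma)T_{\pi(\gamma)}T_{\rho_{j_k}}f,\qquad y_F=\big((x|_F\cdot b^{\otimes k})*\mu^{\otimes k}\big)\otimes\mu^{\otimes(kn-k)},
\end{equation}
where the first factor of $y_F$ lives on the $k$ coordinates that belong to $F$.

Suppose first that $2^i\ge P(2N)^k$. By \eqref{E:face} and \eqref{E:tensor}, the function $Y\one_F$ is within $O(n^{-2})$ of $\xi_{j_k}T_{\rho_{j_k}}f$. The vector $x$ is constant on successive groups of $P$ faces, and in each group $j_k$ runs through a full period. Thus $\|Yx-n^k\bar x\phi\|\le O(n^{k-2})\|x\|_\infty$. Since $\|x\|_\infty\le2^{-i/p}\|x\|_p$, this proves iii).

Suppose now that $2^i<P(2N)^k$. Let $v\in\{0,\dots,k\}$ be maximal with $(2N)^v\le2^i$, so that $2^i\le2PN(2N)^v$. On a face $F$, the vector $x$ is a function $x_F$ of $m_1,\dots,m_{k-v}$ only, and $\|x_F\|_p=(2N)^{-v/p}\|x\one_F\|_p$. Hence
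\[
y_F=\big((x_F\cdot b^{\otimes(k-v)})*\mu^{\otimes(k-v)}\big)\otimes(b*\mu)^{\otimes v}\otimes\mu^{\otimes(kn-k)}
\]
has norm at most $C\|x_F\|_p$. We sum over the $n^k$ faces and use H\"older's inequality to get
\[
\|Yx\|\le O\big(N^{1/p}n^{k/q}\big)\,2^{-i/p}\|x\|_p .
\]
Since $2^s\ge n^k2^i/P$, we also have
\[
n^k|\bar x|\le n^k2^{-s/p}\|x\|_p\le O(n^{k/q})\,2^{-i/p}\|x\|_p .
\]
Finally $N^{1/p}n^{k/q}=n^{k-4/p}\le n^{k-2}$, which proves iii) in this case too.
\end{proof}

\section{Basic blocks of translates for $1<p\le2$}\label{S5}

We need a conditional basis in which long sums have small norm, and we use a dyadic Besov norm for this. Let $\alpha=\frac1p-\frac1{k^2}$, so that $0<\alpha<\frac1p$. On $\R^{2^s}$, $s\ge1$, let $\E_i$ be averaging over the dyadic intervals of length $2^i$. Put $\Delta_i=\E_i-\E_{i+1}$ for $0\le i<s$, and $\Delta_s=\E_s$. These are mutually annihilating projections with sum $Id$, and each has norm at most $2$ on $\ell_p^{2^s}$. Define
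\[
Dx=(2^{-\alpha i}\Delta_ix)_{i=0}^s\in\ell_p^{s+1}(\ell_p^{2^s}),\qquad\|x\|_D=\|Dx\| .
\]
Let $(e_l)$ be the unit vectors of $\R^{2^s}$, and let $\one=\sum_le_l$.

\begin{lem}\label{L:D}
\begin{itemize}
\item[i)] $\frac12\le\|e_l\|_D\le C$, and $\|x\|_p\le C2^s\|x\|_D$.
\item[ii)] $\|\one\|_D=2^{s/k^2}$, and $|\bar x|\,\|\one\|_D\le\|x\|_D$.
\item[iii)] $D$ has a left inverse of norm at most $2$ into $(\R^{2^s},\|\cdot\|_D)$. There are commuting surjective isometries $U_l$ of $\ell_p^{s+1}(\ell_p^{2^s})$ with $De_l=U_lDe_0$.
\item[iv)] The basis constant of $(e_l)$ in $\|\cdot\|_D$ is at most $C$.
\end{itemize}
\end{lem}

\begin{proof}
Parts i) and ii) follow directly from the definition. A left inverse of $D$ is $(y_i)\mapsto\sum_i2^{\alpha i}\Delta_iy_i$. If we identify the index set with $(\Z/2\Z)^s$ through binary digits, then every $\Delta_i$ commutes with the translations of this group. This gives iii).

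For iv), let $\Pi$ be the restriction to an initial interval of indices. The operator $\Delta_i$ acts separately on the dyadic intervals of length $\min(2^{i+1},2^s)$. At most one of them, say $I_i$, is cut by $\Pi$. Therefore
\[
\|\Delta_i\Pi x\|_p\le\|\Delta_ix\|_p+4\|x\one_{I_i}\|_p .
\]
Since $\Delta_jx$ is constant on dyadic intervals of length $2^j$,
\[
2^{-\alpha i}\|x\one_{I_i}\|_p\le\sum_j2^{-\alpha(i-j)}\min\big(1,2^{(i-j+1)/p}\big)\,2^{-\alpha j}\|\Delta_jx\|_p .
\]
The sequence $2^{-\alpha t}\min(1,2^{(t+1)/p})$, $t\in\Z$, is summable because $0<\alpha<1/p$. So Young's inequality gives $\|\Pi x\|_D\le C\|x\|_D$.
\end{proof}

The space $M$ below is obtained by putting the norm $\|\cdot\|_D$ on a sequence of disjoint vectors in $\ell_p$, in the manner of Dilworth, Kalton and Kutzarova \cite{DKK}.

\begin{proof}[Proof of Proposition \ref{P:block} for $1<p\le2$]
As $z^*$ is to have norm one, Lemma~\ref{L:dense} allows us to assume that $\phi\in\Span\{T_\rho f_0:|\rho|<\vp\}$ for some $f_0\in\U$ with bounded support. Let $n$ be a large power of $2$. Let $s$, $g$, $(\sigma_l)$ and $(t_l)$ be given by Proposition~\ref{P:many} for $f_0$, and put $Yx=\sum_lx_lt_lT_{\sigma_l}g$. We apply part iii) of that proposition to each $\Delta_ix$. Since $2^{-i/p}\|\Delta_ix\|_p\le2^{-i/k^2}\|x\|_D$, summing over $i$ gives
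\begin{equation}\label{E:Y}
\|Yx-n^k\bar x\phi\|\le O(n^{k-2})\|x\|_D\qquad(x\in\R^{2^s}).
\end{equation}
Part ii), applied in each coordinate, shows that for all sequences $v_l\in\ell_p(\Z)$,
\begin{equation}\label{E:upper}
\Big\|\sum_lT_{\sigma_l}g\otimes v_l\Big\|+\Big\|\sum_lT_{\sigma_l}f_0\otimes v_l\Big\|\le C\Big(\sum_l\|v_l\|_p^p\Big)^{1/p}.
\end{equation}

\medskip\noindent{\bf Step 1. The space $M$.}
Let $S=\{\pm1,\dots,\pm n\}$, and extend vectors in $\R^S$ by zero to $\Z$. Put
\[
a=\lceil n^{1-1/(2q)}\rceil,\qquad\mu=\mu_a,\qquad\nu=\nu_a,\qquad\tau=n^{1/p-k}\|\one\|_D .
\]
Then $n^{1/p}/a=o(1)$ and $\|\nu\|_p=o(1)$. By Lemma~\ref{L:D} we have $\|\one\|_D\le n$, so $\tau\le n^{1/p+1-k}$. In particular $|\tau t_l|\le1$ for large $n$. The sequences
\[
b_l=\beta_{0,n}+\tau t_l(\delta_0-\beta_{1,n})
\]
are even, belong to $\R^S$, and satisfy $|b_l|\le1$. By \eqref{E:kill} and the choice of $r$,
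\begin{equation}\label{E:res}
b_l*\mu=\tau t_l\mu+y_l,\qquad\text{where }\|y_l\|_p\le Cn^{-k^2-1}.
\end{equation}
For $v\in\R^S$ let
\[
b^*(v)=\langle v,\beta_{0,n}\rangle/\|\beta_{0,n}\|_2^2,\qquad Q_lv=v-b^*(v)b_l .
\]
Then $b^*(b_l)=1$ and $|b^*(\delta_m)|\le C/n$. Hence $|b^*(v)|\le Cn^{-1/p}\|v\|_p$, and $Q_l$ is a projection of norm at most $C$ on $\ell_p(S)$.

Let $M$ be the space of all $c=(c_l)_{0\le l<2^s}$ with $c_l\in\R^S$. Given $c$, we always write $x_l=b^*(c_l)$ and $x=(x_l)$. Define
\[
\|c\|_M^p=\sum_l\|Q_lc_l\|_p^p+n\|x\|_D^p,\qquad z^*(c)=n^{1/p}\|\one\|_D\,\bar x=\tau n^k\bar x .
\]
By Lemma~\ref{L:D} ii), $\|z^*\|\le1$, and the norm $1$ is attained at $c=(b_l)$.

Order the unit vectors of $M$ lexicographically in $(l,m)$. By Lemma~\ref{L:D} iv), the projections onto initial intervals of the index $l$ have norm at most $C$. If only one $c_l$ is nonzero, then $\|c\|_M$ is $C$-equivalent to $\|Q_lc_l\|_p+n^{1/p}|x_l|$, and hence to $\|c_l\|_p$. These two facts show that the basis constant is at most $C$, which is condition i).

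Since $b_l$ and $b^*$ are even, the reflection $m\mapsto-m$ is an isometry of $M$, and $c_l^-=(Q_lc_l)^-$. Thus
\begin{equation}\label{E:parity}
\|c^\pm\|_M\le\|c\|_M\qquad\text{and}\qquad\|c^-\|_p\le\|c\|_M .
\end{equation}

\medskip\noindent{\bf Step 2. The main term.}
Let $K_1$ be a bounded set containing the supports of $\phi$, of $g$ and of all $T_{\sigma_l}g$. Choose $L\in\Z^d$ such that the sets $K_1+mL$, $m\in\Z$, are disjoint, and miss $K$ when $m\ne0$. For $y\in L_p(K_1)$ we identify $y\otimes v$ with $\sum_mv(m)T_{mL}y$. This embeds $\ell_p(\Z;L_p(K_1))$ isometrically in $L_p$. Put
\[
f_1=g\otimes\mu,\qquad\lambda_{l,m}=\sigma_l+mL\quad(m\in S).
\]
Then $\|f_1-f_0\|=o(1)$, and the $\lambda_{l,m}$ are $\vp$-admissible. Define
\[
V_0c=\sum_lT_{\sigma_l}g\otimes\big((Q_lc_l*\mu)\one_{\Z\setminus\{0\}}\big).
\]
This operator maps $M$ into $L_p(K_2)$, where $K_2$ is the union of the sets $K_1+mL$ with $0<|m|\le(r+1)n$. Writing $c_l=Q_lc_l+x_lb_l$ and using \eqref{E:res}, we obtain
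\begin{align*}
\sum_{l,m}c_l(m)T_{\lambda_{l,m}}f_1&=\sum_lT_{\sigma_l}g\otimes(c_l*\mu)\\
&=V_0c+\sum_l(Q_lc_l*\mu)(0)\,T_{\sigma_l}g+\sum_lT_{\sigma_l}g\otimes x_ly_l+\tau Yx\otimes\mu .
\end{align*}
We estimate the last three terms. Since $0\notin S$, we have $|(Q_lc_l*\mu)(0)|\le\|\nu\|_q\|Q_lc_l\|_p$. So the first of them has norm $o(1)\|c\|_M$. By \eqref{E:upper}, \eqref{E:res} and Lemma~\ref{L:D} i), the second has norm at most $Cn^{-k^2-1}\|x\|_p\le Cn^{-1}\|c\|_M$. For the third, \eqref{E:Y} gives
\[
\|\tau Yx-z^*(c)\phi\|\le O(n^{1/p-1})\|x\|_D\le O(n^{-1})\|c\|_M ,
\]
and $\|\mu-\delta_0\|_p=o(1)$. Altogether,
\begin{equation}\label{E:main}
\Big\|\sum_{l,m}c_l(m)T_{\lambda_{l,m}}f_1-V_0c-z^*(c)\phi\Big\|\le o(1)\|c\|_M .
\end{equation}

\medskip\noindent{\bf Step 3. Recovering $c$.}
The operator $V_0$ is not bounded below, so we supplement it with
\[
V_1c=n^{1/p}Dx,\quad V_2c=\sum_lT_{\sigma_l}g\otimes(Q_lc_l*\nu)|_S,\quad V_3c=\sum_lT_{\sigma_l}(g-f_0)\otimes Q_lc_l .
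\]
Here $V_2$ and $V_3$ take values in $\ell_p(S;L_p)$. By \eqref{E:nu} and \eqref{E:upper}, all four operators have norm at most $C$ on $M$.

We claim that $(V_0,V_1,V_2,V_3)$, as an operator into the $\ell_p$-sum of the four target spaces, has a left inverse of norm at most $C$. Since $\mu+\nu=\delta_0$, we have
\[
(V_0c)|_S+V_2c-V_3c=\sum_lT_{\sigma_l}f_0\otimes Q_lc_l ,
\]
where $|_S$ retains the coordinates $m\in S$. The $T_{\sigma_l}f_0$ are disjointly supported and have norm at least $\frac12$. So their norming functionals give an operator of norm at most $2$ from $\ell_p(S;L_p)$ to $\ell_p^{2^s}(\ell_p(S))$ which sends the right side to $(Q_lc_l)_l$. By Lemma~\ref{L:D} iii), an operator of norm at most $2n^{-1/p}$ into $(\R^{2^s},\|\cdot\|_D)$ sends $V_1c$ to $x$. Finally, for arbitrary $v_l\in\R^S$ and $x'\in\R^{2^s}$,
\[
\|(Q_lv_l+x_l'b_l)_l\|_M^p\le C\sum_l\|v_l\|_p^p+n\|x'\|_D^p .
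\]
Composing these maps proves the claim.

\medskip\noindent{\bf Step 4. Realizing $V_1$, $V_2$ and $V_3$.}
Each of these operators has the form required in Lemma~\ref{L:dilate}, with $\eta=o(1)$.
\begin{itemize}
\item For $V_1$ take $h=De_0$, the isometries of Lemma~\ref{L:D} iii), and $W_l=n^{1/p}b^*$. There is one row, and $\eta\le Cn^{1/p-1}$.
\item For $V_2$ take $h=g$, $U_l=T_{\sigma_l}$ and $W_lv=(Q_lv*\nu)|_S$. The entries are at most $\|\nu\|_\infty+Cn^{-1}\|\nu\|_1\le C/a$. So $\eta\le Cn^{1/p}/a$.
\item For $V_3$ take $h=g-f_0$, $U_l=T_{\sigma_l}$ and $W_l=Q_l$. The entries are at most $C$, so $\eta\le Cn^{1/p-2}$.
\end{itemize}
Let $\widetilde V$ be the direct sum of the three resulting orbit operators, say
\[
\widetilde Vc=\sum_{l,m}c_l(m)\widetilde U_{l,m}\widetilde h .
\]
Then $\|\widetilde h\|=o(1)$. By \eqref{E:parity}, $\widetilde V$ has norm at most $C$ on $M$. Moreover $(V_1,V_2,V_3)=R\widetilde V$ for an operator $R$ with $\|R\|\le4$.

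Now fix $n$ so large that the factor $o(1)$ in \eqref{E:main} is less than $\vp/2$, and that the closed ball of radius $\|\widetilde h\|$ about $f_1$ lies in $\U$. Apply Lemma~\ref{L:transfer} to $\widetilde V$, the points $\lambda_{l,m}$ and the set $K\cup K_2$, with a small $\delta$. We get points $\lambda'_{l,m}$, a bounded set $K_3$ disjoint from $K\cup K_2$, and an isometry $J$ into $L_p(K_3)$. Put
\[
f=f_1+J\widetilde h\in\U,\qquad K'=K_2\cup K_3,\qquad A=V_0+J\widetilde V .
\]
Then $\|A\|\le C$. We obtain a left inverse $B$ of norm at most $C$ as follows. Restrict to $K_2$ and to $K_3$, apply the left inverse of $J$ and then $R$ to the second part, and apply the operator from Step 3. This proves ii).

By Lemma~\ref{L:transfer} and continuity of translation,
\[
\max_{l,m}\big\|T_{\lambda'_{l,m}}f-T_{\lambda_{l,m}}f_1-J\widetilde U_{l,m}\widetilde h\big\|\to0\qquad\text{as }\delta\to0 .
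\]
The finite dimensional space $M$ is already fixed. So for small $\delta$ the points $\lambda'_{l,m}$ are $\vp$-admissible, and iii) follows from \eqref{E:main}.
\end{proof}

\section{Open problems}\label{S6}

Our construction leaves the following questions unanswered. The first is motivated by \cite{FLT}, and the second by the frames of \cite{LT3}.

\begin{probs}
\begin{itemize}
\item[i)] For $1<p\le2$, can the generator of a basis of translates for $L_p(\R)$ be nonnegative?
\item[ii)] For $1<p<2$, can such a basis $(T_{\lambda_i}f)$ have $|\lambda_i|$ increasing?
\item[iii)] Can one sequence of translates be a basis of $L_p(\R)$ for all $1<p<\infty$ at once?
\end{itemize}
\end{probs}

\begin{thebibliography}{FOSZ}

\bibitem[AO]{AO} A. Atzmon and A. Olevskii, \emph{Completeness of integer translates in function spaces on $\R$}, J. Approx. Theory \textbf{87} (1996), 291--327.

\bibitem[CW]{CW} R. R. Coifman and G. Weiss, \emph{Transference methods in analysis}, CBMS Regional Conference Series in Mathematics \textbf{31}, Amer. Math. Soc., 1977.

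\bibitem[DKK]{DKK} S. J. Dilworth, N. J. Kalton and D. Kutzarova, \emph{On the existence of almost greedy bases in Banach spaces}, Studia Math. \textbf{159} (2003), 67--101.

\bibitem[FLT]{FLT} D. Freeman, L. Liehr and M. A. Taylor, \emph{Structured coordinate systems in $L^p(\R)$}, arXiv:2610.18709.

\bibitem[FOSZ]{FOSZ} D. Freeman, E. Odell, Th. Schlumprecht and A. Zs\'ak, \emph{Unconditional structures of translates for $L_p(\R^d)$}, Israel J. Math. \textbf{203} (2014), 189--209.

\bibitem[KO]{KO} G. Kozma and A. Olevskii, \emph{Menshov representation spectra}, J. Anal. Math. \textbf{84} (2001), 361--393.

\bibitem[LT1]{LT1} N. Lev and A. Tselishchev, \emph{There are no unconditional Schauder frames of translates in $L^p(\R)$, $1\le p\le2$}, arXiv:2312.01757.

\bibitem[LT2]{LT2} N. Lev and A. Tselishchev, \emph{Schauder frames of discrete translates in $L^2(\R)$}, arXiv:2312.11039.

\bibitem[LT3]{LT3} N. Lev and A. Tselishchev, \emph{Schauder frames of discrete translates in $L^p(\R)$}, Rev. Mat. Iberoam. \textbf{42} (2026), 573--590.

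\bibitem[OSSZ]{OSSZ} E. Odell, B. Sar{\i}, Th. Schlumprecht and B. Zheng, \emph{Systems formed by translates of one element in $L_p(\R)$}, Trans. Amer. Math. Soc. \textbf{363} (2011), 6505--6529.

\bibitem[OZ]{OZ} T. E. Olson and R. A. Zalik, \emph{Nonexistence of a Riesz basis of translates}, in: Approximation Theory (Memphis, TN, 1991), Lecture Notes in Pure and Appl. Math. \textbf{138}, Dekker, 1992, 401--408.

\end{thebibliography}

\end{document}
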